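\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[hidelinks]{hyperref}

\def\ge{\geqslant}
\def\le{\leqslant}
\def\a{\alpha}
\def\b{\beta}
\def\d{\delta}
\def\k{\kappa}
\def\l{\lambda}
\def\s{\sigma}
\def\i{^{-1}}
\def\<{\langle}
\def\>{\rangle}
\def\dw{{\dot w}}
\def\der{{\rm der}}
\newcommand{\BC}{\mathbb C}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\CO}{\mathcal O}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fz}{\mathfrak z}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
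\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Stability of Langlands--Shahidi local factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Shahidi's conjecture on the stability of local coefficients, for every parabolic subgroup of every quasi-split group over a finite extension of $\BQ_p$. Stability begins once the depth of the twisting character exceeds twice the depth of the representation by a constant. It follows that all Langlands--Shahidi $\gamma$-factors are stable.
\end{abstract}

\maketitle

\section{Introduction}

Local $\gamma$-factors simplify after a highly ramified twist. For a Galois representation the twisted factor depends only on the dimension and the determinant \cite{De73}, \cite{DH81}. The analogue for $\GL_m\times\GL_n$ is proved in \cite{JS85}. Shahidi \cite{Sha02} conjectured that this happens throughout the Langlands--Shahidi method: two generic representations with the same central character have the same local coefficient after any sufficiently ramified twist. Cases of this conjecture are a main local input to the functorial transfer from classical groups \cite{CKPSS}, and to the comparison of exterior and symmetric square factors with Artin factors \cite{CST17}.

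Over $p$-adic fields the conjecture has been approached one family at a time. Twists of classical groups by $\GL_1$ are treated in \cite{CPS98}, \cite{CKPSS} and \cite{CPSS08}, and the exterior and symmetric squares in \cite{CST17}. Further cases are due to Shankman \cite{Shank}, She \cite{She}, Shankman--She \cite{SS} and Deng--She \cite{DS}. These proofs express the local factor as a Mellin transform of a partial Bessel function, whose asymptotics must then be studied for each family. In positive characteristic the general case is proved by Gan and Lomel\'i \cite{GL18}, by a global argument based on V.~Lafforgue's parametrization. To our knowledge the general $p$-adic case has remained open. We settle it by a local argument which is uniform in the group and in $p$.

One step of the method has a parallel in the construction of supercuspidal representations by Liu, Nie and Yu \cite{LNY}. They measure a character by its depths $r_\a$ along the coroots, and work with the subgroup lying beyond half of these depths. They then discard a coset by looking at its leading coordinate. If this coordinate belongs to an affine root $f$ below half depth, the dual root $f^\dag=r_\a-f$ lies in the subgroup, and its commutator with $f$ is seen by the character. We use a similar duality to find the support of a function in the image of an intertwining operator.

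\medskip

Let $k$ be a finite extension of $\BQ_p$ with uniformizer $\varpi$. Let $G$ be a quasi-split connected reductive group over $k$ with Borel subgroup $B=TU$, and let $\psi_U$ be a non-degenerate character of $U$. Let $P=MN$ be a proper standard parabolic subgroup, $Z_M$ the center of $M$, and $\Phi_N$ the set of absolute roots in $N$. For an irreducible generic representation $\s$ of $M$ we write $\omega_\s$ for its central character and $C(\s)$ for its local coefficient (\S\ref{subsec:coefficient}). We measure $\s$ by its level (\S\ref{subsec:congruence}), which is at most its Moy--Prasad depth plus a constant.

Fix a finite Galois extension $E/k$ splitting $T$, with norm map $\Nm\colon T(E)\to T(k)$. Following \cite[\S3]{LNY}, for a smooth character $\phi$ of $M$ and a root $\a$ we put
\[r_\a=\min\{i\in\BZ_{\ge0};\ \phi\circ\Nm\circ\a^\vee(1+\varpi^{i+1}\CO_E)=\{1\}\}.\]
Given $m,\k,\d\ge0$, consider the condition
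\[\tag{$\dag$} r_\a\ge 2m+\k\quad\text{and}\quad |r_\a-r_\b|\le\d\qquad\text{for all }\a,\b\in\Phi_N.\]

\begin{remark}
The two inequalities play different roles.
\begin{itemize}
\item The first says that $\phi$ is highly ramified. The factor $2$ cannot be lowered (Remark \ref{sharp}).
\item The second is automatic for the twists that occur in Shahidi's conjecture, and can be dropped when $G$ is split (Corollary \ref{split}). We do not treat characters of non-split groups that violate it.
\end{itemize}
\end{remark}

The main theorem is a formula for the twisted local coefficient.

\begin{theorem}[Theorem \ref{main}]\label{intro-main}
For each $\d$ there is a constant $\k$ with the following property. If $m$ and $\phi$ satisfy $(\dag)$, then there are $z_\phi\in Z_M$ and $\epsilon_\phi\in\BC^\times$ such that
\[C(\s\otimes\phi)=\epsilon_\phi\,\omega_\s(z_\phi)\]
for every irreducible generic representation $\s$ of $M$ of level at most $m$.
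\end{theorem}

Let $\nu$ be a $k$-rational character of $M$ with $\nu(\a^\vee)\ne0$ for all $\a\in\Phi_N$, for example $\nu=\det\Ad|_{\Lie N}$. For a smooth character $\eta$ of $k^\times$ we write $r(\eta)$ for its depth and $\eta_\nu=\eta\circ\nu$. Shahidi's conjecture is the following special case.

\begin{corollary}[Corollary \ref{conjecture}]\label{intro-conj}
There is a constant $\k$ such that
\[C(\s_1\otimes\eta_\nu)=C(\s_2\otimes\eta_\nu)\]
whenever $\s_1,\s_2$ are irreducible generic of level at most $m$, $\omega_{\s_1}=\omega_{\s_2}$, and $r(\eta)\ge2m+\k$.
\end{corollary}

When $P$ is maximal, the local coefficient is a product of $\gamma$-factors attached to representations $R_i$ of ${}^LM$. Each factor is stable separately.

\begin{theorem}[Theorem \ref{gamma}]\label{intro-gamma}
Assume $P$ is maximal. There is a constant $\k$ such that, for $\s$ irreducible generic of level at most $m$ and $r(\eta)\ge 2m+\k$, the factor $\gamma(s,\s\otimes\eta_\nu,R_i,\psi)$ depends on $\s$ only through $\omega_\s$. It equals the Artin factor of a twisted principal series parameter with the same central character.
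\end{theorem}

This covers, for instance, the exterior cubes of $\GL_6$, $\GL_7$ and $\GL_8$, and the factors of degree $27$ and $56$ for groups of type $E_6$ and $E_7$.

The proof evaluates both Whittaker functionals on a single function $f$. It is an eigenvector for a half-depth subgroup, and its eigencharacter is given by $X+e$, where $X$ represents $\phi$ and the principal nilpotent $e$ represents $\psi_U$. The point is to place $X$ and $e$ at the same depth. The intertwining operator then sends $f$ to a function supported near one coset, and near this coset the Whittaker function of $\s$ sees only $\omega_\s$. Half-depth subgroups go back to Howe and to Roche \cite{Roc98}. Eigenvectors attached to $e$ alone are those of Rodier \cite{Rod75} and Howe, and were used for stability in \cite{Bar97} and \cite{CST17}. Lemma \ref{slice} is a standard property of Kostant's slice \cite{Kos78}. Regarding $f$ as localized at the point $X+e$ is the viewpoint of \cite{NV21}.

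\medskip

After fixing notation in \S\ref{sec:pre}, we locate the relevant coset in \S\ref{sec:critical} and construct $f$ in \S\ref{sec:test}. The other cosets are discarded in \S\ref{sec:vanish}. Theorem \ref{intro-main} is proved in \S\ref{sec:formula}, and Corollary \ref{intro-conj} and Theorem \ref{intro-gamma} are deduced in \S\ref{sec:gamma}.

\section{Preliminary}\label{sec:pre}

We fix a non-trivial character $\psi$ of $k$ and extend the valuation to $\bar k$ with $\val(\varpi)=1$. Algebraic groups over $k$ are identified with their groups of $k$-points. Representations are smooth and complex.

\subsection{Roots and Lie algebras}
Let $\bar B=T\bar U$ and $\bar P=M\bar N$ be opposite to $B$ and $P$. Put $U_M=U\cap M$, and define $\bar U_M$, $B_M$ and $\bar B_M$ in the same way. Let $\fg$ be the Lie algebra of the derived group $G_\der$, with Killing form $\<\ ,\ \>$. For an algebraic subgroup $Q\subseteq G$ we put $\fq=\fg\cap\Lie Q$. Let $\fz$ be the center of $\fm$ and $\fm'=[\fm,\fm]$. Then
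\[\fg=\bar\fn\oplus\fz\oplus\fm'\oplus\fn.\]
The Killing form pairs $\bar\fn\oplus\fz$ perfectly with $\fn\oplus\fz$, and the orthogonal complement of $\fn\oplus\fz$ is $\fm'\oplus\fn$.

Let $\fg=\bigoplus_i\fg(i)$ be the grading by height, and let $2\rho^\vee$ be the sum of the positive coroots. Both are defined over $k$. There is a unique $e\in\fg(-1)$ such that
\[\psi_U(\exp Z)=\psi(\<e,Z\>)\qquad(Z\in\fu).\]
Non-degeneracy means that $e$ has a non-zero component in the root space of $-\a$ for each simple root $\a$. We write $e_M$ for the component of $e$ in $\fm$.

Let $w$ be the shortest element in the coset $W_Mw_\ell$, where $w_\ell$ is the longest element of the Weyl group and $W_M$ is the Weyl group of $M$. Then $P_1=w\i\bar Pw$ is a standard parabolic subgroup $M_1N_1$ with $M_1=w\i Mw$, and $w$ maps the simple roots of $M_1$ to those of $M$. Let $\dw\in G_\der$ be the Tits lift of $w$ for the pinning defined by $e$. It satisfies $\Ad(\dw)e_{M_1}=e_M$.

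\subsection{Congruence subgroups}\label{subsec:congruence}
Fix an $\CO_k$-lattice $L\subseteq\fg$ which is the sum of its intersections with the weight spaces of the maximal split subtorus of $T$. Put $K_i=\exp(\varpi^iL)$ for $i\in\BZ_{\ge0}$. We take $L$ small enough for the following standard properties to hold. The first two follow from the Campbell--Hausdorff formula.
\begin{itemize}
\item[(K1)] $K_i$ is a compact open subgroup of $G_\der$. For $Z,Z'\in\varpi^iL$ we have $\log(\exp Z\exp Z')\in Z+Z'+\varpi^{2i}L$.
\item[(K2)] $K_i\cap Q=\exp(\varpi^iL\cap\fq)$ for each algebraic subgroup $Q$. The group $K_i$ has an Iwahori decomposition with respect to $(\bar N,M,N)$, and $K_i\cap M$ has one with respect to $(U_M,T,\bar U_M)$.
\item[(K3)] For each compact set $\CC\subseteq G$ there is $c$ such that $g^{\pm1}K_{i+c}g^{\mp1}\subseteq K_i$ for all $g\in\CC$ and $i\ge0$.
\end{itemize}

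An irreducible representation $\s$ of $M$ has \emph{level at most} $m\in\BZ_{\ge0}$ if it has a non-zero vector fixed by $K_m\cap M$. In this case $\omega_\s$ is trivial on $K_m\cap Z_M$. The level is unchanged by unramified twists and by passing to the contragredient.

\subsection{Local coefficients}\label{subsec:coefficient}
Let $\s$ be an irreducible representation of $M$ which is generic for $\psi_U|_{U_M}$, with Whittaker functional $\l\neq0$. Let $I_{\bar P}(\s)$ and $I_P(\s)$ be the normalized induced representations, with $G$ acting by right translation. Fix Haar measures. For $f\in I_{\bar P}(\s)$ and $f'\in I_P(\s)$ put
\begin{gather*}
Af(g)=\int_Nf(ng)\,dn,\qquad \Lambda(f)=\int_N\l(f(n))\,\psi_U(n)\i\,dn,\\
\Lambda'(f')=\int_{N_1}\l(f'(\dw n_1))\,\psi_U(n_1)\i\,dn_1.
\end{gather*}
We use the following facts from \cite[\S2]{CS80} and \cite[\S\S2--3]{Sha81}. For a Zariski dense set of unramified twists of $\s$ the first integral converges absolutely and defines an intertwining operator $A\colon I_{\bar P}(\s)\to I_P(\s)$. The other two integrals, taken over large compact open subgroups, become constant and define non-zero Whittaker functionals. There is a rational function $C$ on the unramified twists of $\s$, the \emph{local coefficient}, such that
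\begin{equation}\label{eq:def}
\Lambda=C(\s)\,\Lambda'\circ A.
\end{equation}

In Shahidi's notation this is the local coefficient of the representation $\s\circ\Ad(\dw)$ of $M_1$. Every standard Levi subgroup occurs as $M_1$. Other choices of measures and of compatible Weyl representatives multiply $C(\s)$ by a constant and a value of $\omega_\s$, which does not affect our statements.

\section{The critical coset}\label{sec:critical}

\subsection{The depths $r_\a$}
We first represent $\phi$ by an element of $\fz$.

\begin{lemma}\label{depth}
There is $c_0\in\BZ_{\ge 0}$ such that for every character $\phi$ of $M$ there is $X_\phi\in\fz$ satisfying

(1) $\phi(\exp Z)=\psi(\<X_\phi,Z\>)$ for $Z\in\fm\cap\varpi^{c_0}L$;

(2) $|r_\a+\val\a(X_\phi)|\le c_0$ for each root $\a$ with $r_\a>c_0$.
\end{lemma}
\begin{proof}
The commutator subgroup of $M$ is open in $M_\der$. So on a lattice in $\fm$ which does not depend on $\phi$, the function $\phi\circ\exp$ is a character factoring through the projection to $\fz$. The Killing form is non-degenerate on $\fz$ and $\fz\perp\fm'$. This gives (1).

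Let $H_\a=d\a^\vee(1)$. For $y$ in a neighbourhood of $0$ in $E$ which does not depend on $\phi$, (1) gives
\[\phi\circ\Nm\circ\a^\vee(\exp y)=\psi\big(\Tr_{E/k}(y\<X_\phi,H_\a\>)\big).\]
Here $\<X_\phi,H_\a\>$ is a fixed non-zero rational multiple of $\a(X_\phi)$. As $\exp(\varpi^i\CO_E)=1+\varpi^i\CO_E$ for large $i$, (2) follows after enlarging $c_0$.
\end{proof}

Until the end of \S\ref{sec:formula} we fix $\d$, and $m$ and $\phi$ satisfying $(\dag)$ with $\k>c_0$. Put
\[j=\lfloor\tfrac12\min_{\a\in\Phi_N}r_\a\rfloor,\qquad X=\varpi^{2j}X_\phi,\qquad\psi_j(x)=\psi(\varpi^{-2j}x).\]
By Lemma \ref{depth}, $X$ lies in the compact set
\[\Omega=\{Y\in\fz;\ |\val\a(Y)|\le\d+c_0+1\text{ for all }\a\in\Phi_N\},\]
and $\phi(\exp Z)=\psi_j(\<X,Z\>)$ for $Z\in\fm\cap\varpi^{c_0}L$.

By a \emph{constant} we mean a non-negative integer depending only on $\d$ and the data fixed in \S\ref{sec:pre}. In particular it does not depend on $\phi$, $j$, $X$, $m$ or $\s$. The letter $c$ denotes a constant which may change from one occurrence to the next. Since $j-m\ge(\k-1)/2$, we may assume that $j-m$ exceeds any given constant. We do so finitely many times, and this is how $\k$ is chosen.

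\subsection{The element $X+e$}
In this subsection $X$ is an arbitrary element of $\Omega$.

\begin{lemma}\label{critical}
(1) There is a unique $g_X\in\bar N$ with $\Ad(g_X)(X+e)=X+e_M$. It depends continuously on $X$.

(2) For $g\in G$ we have $\Ad(g)(X+e)\in X+\fm'+\fn$ if and only if $g\in Pg_X$.
\end{lemma}
\begin{proof}
The operator $\ad X$ is invertible on $\bar\fn$, and $\ad e_M$ is nilpotent and commutes with it. So $\ad(X+e_M)$ is invertible on each step of the lower central series of $\bar\fn$. Solving step by step, we find that $\bar n\mapsto\Ad(\bar n\i)(X+e_M)$ is a bijection from $\bar N$ to $X+e_M+\bar\fn$, whose inverse is continuous in $X$. As $e-e_M\in\bar\fn$, (1) follows.

The set $X+\fm'+\fn$ is $P$-stable and contains $X+e_M$. For (2) it therefore suffices to show that $\Ad(g)(X+e_M)\in X+\fm'+\fn$ implies $g\in P$. We may work over $\bar k$. The Jordan components $\Ad(g)X$ and $\Ad(g)e_M$ lie in $\fp$, and nilpotent elements of $\fp$ lie in $\fm'+\fn$. Hence $\Ad(g)X\in X+\fm'+\fn$. After multiplying $g$ on the left by an element of $P$ we may assume that $\Ad(g)X\in\ft$. Then $\Ad(g)X=yX$ for some $y$ in the Weyl group, and
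\[\tag{a} {\rm pr}(yX)=X,\]
where ${\rm pr}\colon\ft\to\fz$ is the orthogonal projection.

Let $\ft_\BQ$ be the rational span of the coroots. It is preserved by $y$ and ${\rm pr}$, and the Killing form is positive definite on it. Write $X=\sum_ib_iX_i$, where $X_i\in\ft_\BQ\cap\fz$ and the $b_i\in\bar k$ are linearly independent over $\BQ$. By (a), ${\rm pr}(yX_i)=X_i$ for all $i$. Since $yX_i$ and $X_i$ have the same length, $yX_i=X_i$. Thus $g$ centralizes $X$. The centralizer of $X$ is $M$, because $\a(X)\neq0$ for $\a\in\Phi_N$ and $k$ has characteristic zero.
\end{proof}

\begin{lemma}\label{slice}
Let $Q\supseteq\bar B$ be a parabolic subgroup, $Y\in e+\fb$ and $g\in G$. If $\Ad(g)Y\in\fq$, then $g\in QU$. The same holds with $(G,B,e)$ replaced by $(M,B_M,e_M)$.
\end{lemma}
\begin{proof}
Write $g=q\dot yu$ with $q\in Q$, $u\in U$ and $\dot y$ normalizing $T$. The element $\Ad(u)Y$ lies in $e+\fb$ and in $\Ad(\dot y\i)\fq$. The latter is $T$-stable, so it contains the root space of $-\a$ for every simple root $\a$. Hence $\dot y\i Q\dot y\supseteq\bar B$. Conjugate parabolic subgroups containing the same Borel subgroup are equal, so $\dot y\in Q$. The proof for $M$ is identical.
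\end{proof}

Let $\bar N^\circ=\bar N\cap P\dw N_1$, which is Zariski open in $\bar N$. For $\bar n\in\bar N^\circ$ there are unique elements $n_1(\bar n)\in N_1$ and $\mu(\bar n)\in M\cap G_\der$ such that
\[\dw\,n_1(\bar n)\in N\mu(\bar n)\,\bar n.\]
Both maps are morphisms of varieties.

\begin{proposition}\label{central}
We have $g_X\in\bar N^\circ$ and
\[\mu(g_X)=u_X\,z_X\,\bar u_X\quad\text{with }u_X\in U_M,\ z_X\in Z_M,\ \bar u_X\in\bar U_M.\]
The three factors depend continuously on $X$.
\end{proposition}
\begin{proof}
We have $X+e\in e+\fb$ and $\Ad(g_X)(X+e)\in\fp$. Apply Lemma \ref{slice} to $Q=\dw\i P\dw$ and $g=\dw\i g_X$. It gives $g_X\in P\dw U=P\dw N_1$.

Write $\dw n_1=n\mu g_X$ with $\mu=\mu(g_X)$ and $n\in N$, and apply both sides to $X+e$. On the right we get an element of $X+\Ad(\mu)e_M+\fn$. On the left we get an element of
\[\Ad(\dw)(e+\fb)\subseteq e_M+\fb_M+\fn+\bar\fn,\]
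where we use that $\Ad(\dw)$ maps $e_{M_1}$ to $e_M$ and $\fb_{M_1}$ to $\fb_M$. Comparing components in $\fm$ gives
\[\tag{a} \Ad(\mu)e_M\in e_M+\fb_M.\]
Apply Lemma \ref{slice} for $M$ to $Q=\bar B_M$, $Y=\Ad(\mu)e_M$ and $g=\mu\i$. We obtain $\mu=uz\bar u$ with $u\in U_M$, $z\in T$ and $\bar u\in\bar U_M$. The set $e_M+\fb_M$ is $U_M$-stable, so (a) gives $\Ad(z\bar u)e_M\in e_M+\fb_M$. The component of $\Ad(z\bar u)e_M$ in $\fg(-1)$ is $\Ad(z)e_M$. Hence $\Ad(z)e_M=e_M$. So every simple root of $M$ is trivial on $z$, that is, $z\in Z_M$. The last assertion follows from the continuity of $g_X$ and of the coordinates on the big cell.
\end{proof}

We fix a compact open subgroup $\bar U_0\subseteq\bar U_M$ which contains $K_0\cap\bar U_M$ and $\bar u_X$ for all $X\in\Omega$.

\section{The test function}\label{sec:test}

Let $\s$ be an irreducible generic representation of $M$ of level at most $m$, with Whittaker functional $\l$. We assume until the proof of Theorem \ref{main} that the operator $A$ converges on $I_{\bar P}(\s\otimes\phi)$ and that $C$ has no pole at $\s\otimes\phi$.

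\subsection{Rescaling}
Put $t=2\rho^\vee(\varpi^{-j})\in T$. It acts on $\fg(i)$ by $\varpi^{-2ij}$. Define
\[\xi(u)=\psi_U(tut\i)\quad(u\in U),\qquad\l_j=\l\circ\s(t).\]
Then $\xi(\exp Z)=\psi_j(\<e,Z\>)$ for $Z\in\fu$, and $\l_j\circ\s(u)=\xi(u)\l_j$ for $u\in U_M$.

\begin{lemma}\label{rescale}
There are $z'\in Z_M$ and $b\in\BC^\times$, independent of $\s$, such that for all $f\in I_{\bar P}(\s\otimes\phi)$ we have
\[\int_N\l_j(f(n))\,\xi(n)\i dn=b\,\omega_\s(z')\,C(\s\otimes\phi)\int_{N_1}\l_j(Af(\dw n_1))\,\xi(n_1)\i dn_1.\]
\end{lemma}
\begin{proof}
Put $z'=t\i\dw t\dw\i$. If $\a$ is a simple root of $M$, then $w\i\a$ is simple, and so $\a(z')=1$. Hence $z'\in Z_M$. Apply \eqref{eq:def} to the right translate of $f$ by $t$, and substitute $tnt\i$ for $n$ and $tn_1t\i$ for $n_1$. The integrands then involve $f(tn)$ and $Af(\dw tn_1)=Af(tz'\dw n_1)$. Moving $t$ and $tz'$ outside gives the formula, where $b$ is a product of Jacobians and of values of $\phi$ and of modulus characters.
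\end{proof}

\begin{lemma}\label{vector}
There is a constant $c_1$, and a vector $v_0$ in $\s$ with $\l_j(v_0)=1$, such that $v_0$ is fixed by $K_{m+c_1}\cap T$ and by $\bar U_0$.
\end{lemma}
\begin{proof}
Fix a compact set $\CC_M$ with $M=U_MT\CC_M$. Take a non-zero vector fixed by $K_m\cap M$. Its Whittaker function is non-zero, so it is non-zero somewhere on $T\CC_M$. By (K3) we obtain a constant $c_1$, a vector $v'$ fixed by $K_{m+c_1}\cap M$, and $t'\in T$ with $\l(\s(t')v')\ne0$. Scale $v'$ so that this value is $1$.

It follows that $\psi_U$ is trivial on $t'(K_{m+c_1}\cap U_M)t'^{-1}$. This means that $\psi(\<\Ad(t'^{-1})e_M,Z\>)=1$ for all $Z\in\fu_M\cap\varpi^{m+c_1}L$. So $\Ad(t'^{-1})e_M\in\varpi^{-m-c}L$. Looking at the component in the root space of $-\a$, we get $\val\a(t')\ge-m-c$ for each simple root $\a$ of $M$.

Put $y=t\i t'$ and $v_0=\s(y)v'$. Then $\l_j(v_0)=1$, and $v_0$ is fixed by $K_{m+c_1}\cap T$. We have $\val\a(y)\ge2j-m-c\ge0$ for the simple roots of $M$, and hence for all its positive roots. Therefore
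\[\Ad(y\i)(\log\bar U_0)\subseteq\varpi^{2j-m-c}L\subseteq\varpi^{m+c_1}L,\]
where the last inclusion holds because $j-m$ is large. So $y\i\bar U_0y$ fixes $v'$, and $\bar U_0$ fixes $v_0$.
\end{proof}

\subsection{The group $H$}
Choose a constant $c_2\ge c_0$ such that $\psi$ is trivial on $\varpi^{2c_2}\<e,L\>$ and on $\varpi^{2c_2}\<Y,L\>$ for all $Y\in\Omega$. Put $H=K_{j+c_2}$. By (K1), the formulas
\[\theta_0(\exp Z)=\psi_j(\<e,Z\>),\qquad\theta(\exp Z)=\psi_j(\<X+e,Z\>)\]
define characters of $H$. The character $\theta_0$ is trivial on $H\cap\bar B$ and equals $\xi$ on $H\cap U$. We have $\theta=\theta_0$ on $H\cap N$ and on $H\cap\bar N$, and $\theta=\phi\theta_0$ on $H\cap M$.

Using the Haar measure of total mass $1$, define
\[v=\int_{H\cap U_M}\xi(u)\i\s(u)v_0\,du.\]
Clearly $\l_j(v)=1$.

\begin{proposition}\label{test}
There is a function $f\in I_{\bar P}(\s\otimes\phi)$, supported on $\bar PH=\bar P(H\cap N)$, such that $f(1)=v$ and $f(gh)=\theta(h)f(g)$ for $g\in G$ and $h\in H$. It satisfies
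\[\int_N\l_j(f(n))\,\xi(n)\i dn=\vol(H\cap N).\]
\end{proposition}
\begin{proof}
By Lemma \ref{vector}, $v_0$ is fixed by $H\cap\bar B_M$. By (K2), $v$ is therefore the average of $\theta_0(h)\i\s(h)v_0$ over $h\in H\cap M$. So $H\cap M$ acts on $v$ by $\theta_0$ in $\s$, and by $\theta$ in $\s\otimes\phi$. As $\theta$ is trivial on $H\cap\bar N$, the function $f$ is well defined. Its restriction to $N$ is $\xi(n)v$ on $H\cap N$ and zero elsewhere, which gives the integral.
\end{proof}

\section{Vanishing results}\label{sec:vanish}

The function $Af$ is again a $\theta$-eigenvector of $H$. The aim of this section is the following statement.

\begin{proposition}\label{support}
There is a constant $c_3$ such that $Af$ vanishes outside $P(K_{j-c_3}\cap\bar N)g_X$.
\end{proposition}

Fix a compact set $\CC\subseteq G$ with $G=P\CC$ which contains $(K_0\cap\bar N)g_Y$ for all $Y\in\Omega$. For $g\in G$ and $Y\in\Omega$ let $D(g,Y)$ be the component in $\bar\fn\oplus\fz$ of $\Ad(g)(Y+e)-Y$. By Lemma \ref{critical}, $D(g,Y)=0$ if and only if $g\in Pg_Y$.

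\subsection{Dual levels}
The next two lemmas are the counterpart of the dual root argument in \cite[\S5]{LNY}. A coordinate in $\bar N$ of level $l$ is detected by elements of $N$ of level about $2j-l$. If $l$ is below $j$ by a constant, these elements have conjugates in $H$, and they force the function to vanish.

\begin{lemma}\label{obstruction}
There is a constant $c_4$ such that $D(g,X)\in\varpi^{j-c_4}L$ for every $g\in\CC$ with $Af(g)\ne0$.
\end{lemma}
\begin{proof}
By (K3) there is a constant $c\ge c_2$ with $g\i K_{j+c}g\subseteq H$ for all $g\in\CC$. Let $Z\in\varpi^{j+c}L$ lie in $\fn$ or in $\fz$. As $Af$ is a $\theta$-eigenvector,
\[Af(\exp(Z)g)=\psi_j(\<\Ad(g)(X+e),Z\>)\,Af(g).\]
On the other hand, $Af\in I_P(\s\otimes\phi)$ gives
\[Af(\exp(Z)g)=\psi_j(\<X,Z\>)\,Af(g).\]
Indeed, for $Z\in\fn$ the function $Af$ is invariant under $\exp Z$ and $\<X,Z\>=0$. For $Z\in\fz$ we use that $\omega_\s$ and the modulus character are trivial on $K_m\cap Z_M$.

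Hence $\psi_j(\<D(g,X),Z\>)=1$ for all such $Z$. The pairing between $\bar\fn\oplus\fz$ and $\fn\oplus\fz$ is perfect, and $\psi_j(x)=\psi(\varpi^{-2j}x)$. The lemma follows.
\end{proof}

\begin{lemma}\label{leading}
There is a constant $c_5$ with the following property. If $l\ge 2c_5$ and $\bar n\in K_l\cap\bar N$ does not lie in $K_{l+1}$, then $D(\bar ng_X,X)\notin\varpi^{l+c_5}L$.
\end{lemma}
\begin{proof}
Put $Y=X+e_M$ and $Z=\log\bar n$. Since $e_M\in\fm'$, we have
\[D(\bar ng_X,X)=\Ad(\bar n)Y-Y=[Z,Y]+\sum_{i\ge2}\frac{(\ad Z)^i}{i!}Y.\]
The sum has a bounded number of terms and $\Omega$ is compact, so it lies in $\varpi^{2l-c}L$. The inverse of $\ad Y$ on $\bar\fn$ is bounded uniformly for $X\in\Omega$. As $Z\notin\varpi^{l+1}L$, this gives $[Z,Y]\notin\varpi^{l+c'}L$ for a constant $c'$. Take $c_5=\max\{c,c'\}$. For $l\ge2c_5$ we have $2l-c\ge l+c_5$, and the lemma follows.
\end{proof}

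\subsection{End of the proof}
\begin{proof}[Proof of Proposition \ref{support}]
The set $P(K_{2c_5}\cap\bar N)$ is open in $G$, and $g_Y$ is continuous in $Y$. So
\[\{(g,Y)\in\CC\times\Omega;\ g\notin P(K_{2c_5}\cap\bar N)g_Y\}\]
is compact. The continuous function $D$ has no zero on it. Hence there is a constant $c$ such that $D$ takes no value in $\varpi^cL$ on this set. As $j$ is large and $G=P\CC$, Lemma \ref{obstruction} shows that $Af$ vanishes outside $P(K_{2c_5}\cap\bar N)g_X$.

Now suppose that $Af(\bar ng_X)\ne0$ with $1\neq\bar n\in K_{2c_5}\cap\bar N$. Let $l$ be maximal with $\bar n\in K_l$. Since $\bar ng_X\in\CC$, Lemmas \ref{obstruction} and \ref{leading} give $l+c_5>j-c_4$. So we may take $c_3=c_4+c_5$.
\end{proof}

\section{The stability formula}\label{sec:formula}

\subsection{The Whittaker function near $\mu(g_X)$}
The representation $\s$ enters the computation only through the following values.

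\begin{lemma}\label{universal}
Let $c_6$ be a constant, and assume that $j-m$ is large in terms of $c_6$. There is a function $J$ on $\mu(g_X)(K_{j-c_6}\cap M)$, independent of $\s$, such that
\[\l_j(\s(g)v)=\omega_\s(z_X)\,J(g)\]
for all $g$ in this set.
\end{lemma}
\begin{proof}
The set is stable under right multiplication by $H\cap U_M$. By the definition of $v$, it is enough to prove the statement with $v_0$ in place of $v$.

Let $g=\mu(g_X)h$ with $h\in K_{j-c_6}\cap M$. By Proposition \ref{central},
\[g=u_Xz_X\,(\bar u_Xh\bar u_X\i)\,\bar u_X.\]
By (K3), $\bar u_Xh\bar u_X\i$ lies in $K_{j-c_6-c}\cap M\subseteq K_{m+c_1}\cap M$. Using (K2) and the fact that $z_X$ is central in $M$, we get
\[g=u\,z_X\,t'\,\bar u\quad\text{with }u\in U_M,\ t'\in K_{m+c_1}\cap T,\ \bar u\in\bar U_0.\]
By Lemma \ref{vector}, $t'\bar u$ fixes $v_0$. Hence $\l_j(\s(g)v_0)=\omega_\s(z_X)\xi(u)$, and $u$ depends only on $g$.
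\end{proof}

\subsection{The second integral}
\begin{proposition}\label{second}
There is $I\in\BC$, independent of $\s$, such that
\[\int_{N_1}\l_j(Af(\dw n_1))\,\xi(n_1)\i dn_1=\omega_\s(z_X)\,I.\]
\end{proposition}
\begin{proof}
Put $\Sigma=(K_{j-c_3}\cap\bar N)g_X$. The set $\{g_Y;\ Y\in\Omega\}$ is a compact subset of $\bar N^\circ$, and the morphism $\mu$ is Lipschitz on a compact neighbourhood of it. As $j$ is large, it follows that
\[\tag{a}\Sigma\subseteq\bar N^\circ\quad\text{and}\quad\mu(\Sigma)\subseteq\mu(g_X)(K_{j-c}\cap M).\]
By Proposition \ref{support}, the integrand is supported on the compact set $n_1(\Sigma)$, which does not depend on $\s$. It suffices to show that for each $\bar n\in\Sigma$ the value $\l_j(Af(\dw\,n_1(\bar n)))$ is $\omega_\s(z_X)$ times a number independent of $\s$.

Write $\mu=\mu(\bar n)$, and let $\Delta_P$ be the modulus character of $P$. Then
\[\tag{b}\l_j(Af(\dw\,n_1(\bar n)))=(\Delta_P^{1/2}\phi)(\mu)\int_N\l_j\big(\s(\mu)f(n\bar n)\big)\,dn.\]
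The integral runs over the set of $n\in N$ with $n\bar n\in\bar PH$, which does not depend on $\s$. Let $n$ be in this set. Since $\bar n\in\bar P\cap\CC$, we have
\[n\in\bar P\,\bar nH\bar n\i\subseteq\bar PK_{j-c},\]
and so $n\in K_{j-c}\cap N$ by (K2). Applying (K3) and (K2) to $\bar n\i n\bar n$, we can write
\[n\bar n\in\bar N\,m'n'\quad\text{with }m'\in K_{j-c}\cap M,\ n'\in N.\]
As $n\bar n\in\bar P(H\cap N)$, we have $n'\in H$. Therefore
\[\l_j\big(\s(\mu)f(n\bar n)\big)=\phi(m')\,\xi(n')\,\l_j(\s(\mu m')v).\]
By (a), $\mu m'\in\mu(g_X)(K_{j-c_6}\cap M)$ for a constant $c_6$. By Lemma \ref{universal} the right side is $\omega_\s(z_X)\phi(m')\xi(n')J(\mu m')$. Substituting this into (b) finishes the proof.
\end{proof}

\begin{theorem}\label{main}
For each $\d$ there is a constant $\k$ such that, if $m$ and $\phi$ satisfy $(\dag)$, there are $z_\phi\in Z_M$ and $\epsilon_\phi\in\BC^\times$ with
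\[C(\s\otimes\phi)=\epsilon_\phi\,\omega_\s(z_\phi)\]
for every irreducible generic $\s$ of level at most $m$.
\end{theorem}
\begin{proof}
First let $\s$ be as in \S\ref{sec:test}. Lemma \ref{rescale} and Propositions \ref{test} and \ref{second} give
\[\vol(H\cap N)=b\,I\,\omega_\s(z'z_X)\,C(\s\otimes\phi).\]
In particular $I\ne0$. So the formula holds with $z_\phi=(z'z_X)\i$ and $\epsilon_\phi=\vol(H\cap N)/(bI)$, and neither depends on $\s$.

For a general $\s$ of level at most $m$, the assumptions of \S\ref{sec:test} hold for a Zariski dense set of unramified twists. Both sides of the formula are rational functions of the twist, so it holds for all of them.
\end{proof}

\section{Stability of $\gamma$-factors}\label{sec:gamma}

\subsection{Two families of twists}
Let $\nu$ be a $k$-rational character of $M$ such that $\nu(\a^\vee)\ne0$ for all $\a\in\Phi_N$.

\begin{corollary}\label{conjecture}
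There is a constant $\k$, depending also on $\nu$, such that the following holds. Let $\s_1,\s_2$ be irreducible generic of level at most $m$ with $\omega_{\s_1}=\omega_{\s_2}$. If $r(\eta)\ge2m+\k$, then $C(\s_1\otimes\eta_\nu)=C(\s_2\otimes\eta_\nu)$.
\end{corollary}
\begin{proof}
For $\phi=\eta_\nu$ we have $\phi\circ\Nm\circ\a^\vee=(\eta\circ\Nm_{E/k})^{\nu(\a^\vee)}$. Write $\eta(\exp y)=\psi(xy)$ for $y$ in a fixed neighbourhood of $0$. As in the proof of Lemma \ref{depth}, when $r(\eta)$ is large both $r(\eta)$ and the $r_\a$ with $\a\in\Phi_N$ differ from $-\val x$ by bounded amounts. So $(\dag)$ holds with $\d$ depending only on $\nu$ and the fixed data, and Theorem \ref{main} applies.
\end{proof}

\begin{corollary}\label{split}
If $G$ is split, Theorem \ref{main} holds without the second inequality in $(\dag)$.
\end{corollary}
\begin{proof}
If $P$ is maximal, then $\dim\fz=1$, so the roots in $\Phi_N$ are proportional on $\fz$. By Lemma \ref{depth}, the second inequality then follows from the first for a fixed $\d$.

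In general we use the factorization \cite[Proposition 3.2.1]{Sha81}. It writes $C(\s)$ as a finite product of local coefficients of Weyl conjugates of $\s$, each taken for a maximal parabolic subgroup of a Levi subgroup of $G$. The roots in the corresponding unipotent radicals are conjugates of roots in $\pm\Phi_N$. Conjugation increases the level by at most a constant, and $r_{-\a}=r_\a$. So the maximal case applies to each factor.
\end{proof}

\subsection{The individual factors}
Assume that $P$ is maximal. Let $\tilde\a$ be the rational multiple of $\det\Ad|_\fn$ which takes the value $1$ on the simple coroots outside $M$. The adjoint representation of ${}^LM$ on the Lie algebra of the dual unipotent radical is $\bigoplus_{i=1}^aR_i$. The weights of $R_i$ are the coroots $\a^\vee$ with $\a\in\Phi_N$ and $\tilde\a(\a^\vee)=i$. There is a non-zero integer $d$ such that $\nu(\a^\vee)=di$ for these weights.

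Shahidi attaches factors $\gamma(s,\s,R_i,\psi)$ to each irreducible representation $\s$ of $M$ which is generic for some Whittaker datum. We need three of their properties.
\begin{itemize}
\item[(S1)] For a fixed Whittaker datum, $\prod_i\gamma(is,\s,R_i,\psi)$ is a local coefficient of $\s^\vee\otimes|\tilde\a|^s$, up to a non-zero factor which depends on $\s$ at most through $\omega_\s$ \cite[Theorem 3.5]{Sha90}.
\item[(S2)] For each $i$ there is a quasi-split group $G_i$ which has $M$ as a maximal Levi subgroup, and whose positive coroots outside $M$ are the weights of $R_i,R_{2i},\dots$. The factors attached to $(G_i,M)$ are the $\gamma(s,\s,R_{li},\psi)$ with $l\ge1$ \cite[Theorem 3.5 and Proposition 4.1]{Sha90}.
\item[(S3)] Let $\chi$ be a character of $T$ with Langlands parameter $\varphi_\chi$. If $\s$ is a generic constituent of the principal series of $M$ induced from $\chi$, then $\gamma(s,\s,R_i,\psi)$ is the Artin factor $\gamma(s,R_i\circ\varphi_\chi,\psi)$. This is multiplicativity \cite[Theorem 3.5]{Sha90} together with \cite{KS88}.
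\end{itemize}

\begin{theorem}\label{gamma}
There is a constant $\k$, depending also on $\nu$, with the following property. Let $\s$ be irreducible of level at most $m$ and generic for some Whittaker datum. Let $\chi$ be a character of $T$ which extends $\omega_\s$ and is trivial on $K_m\cap T$. If $r(\eta)\ge2m+\k$, then for all $i$
\[\gamma(s,\s\otimes\eta_\nu,R_i,\psi)=\gamma\big(s,(R_i\circ\varphi_\chi)\otimes\eta^{di},\psi\big).\]
Such a $\chi$ exists, so the left side depends on $\s$ only through $\omega_\s$.
\end{theorem}
\begin{proof}
The character $\omega_\s$ is trivial on $K_m\cap Z_M$. So it extends to the open subgroup $Z_M(K_m\cap T)$ of $T$, trivially on $K_m\cap T$, and then to $T$. This gives $\chi$.

There are finitely many Whittaker data for $M$ up to conjugacy, so we may fix the one for which $\s$ is generic. Let $\s_\chi$ be the constituent of the principal series induced from $\chi$ which is generic for it. Its central character is $\omega_\s$. Its Jacquet module contains a Weyl conjugate of $\chi$, so by Jacquet's lemma it has level at most $m+c$.

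The coroots of $G_i$ are coroots of $G$. Hence $\nu$ satisfies our hypothesis for $G_i$, and $\s$ and $\s_\chi$ have level at most $m+c$ with respect to $G_i$. Apply Corollary \ref{conjecture} for $G_i$ to the contragredients of $\s$ and $\s_\chi$, twisted by unramified characters. By (S1) and (S2) we obtain, for every $i$,
\[\prod_{l\ge1}\gamma(ls,\s\otimes\eta_\nu,R_{li},\psi)=\prod_{l\ge1}\gamma(ls,\s_\chi\otimes\eta_\nu,R_{li},\psi).\]
By descending induction on $i$, the terms with $l=1$ are equal. Finally, $\s_\chi\otimes\eta_\nu$ is a constituent of the principal series induced from $\chi\eta_\nu$, and $R_i\circ\varphi_{\chi\eta_\nu}=(R_i\circ\varphi_\chi)\otimes\eta^{di}$. The theorem follows from (S3).
\end{proof}

\begin{remark}\label{sharp}
The factor $2$ is optimal, already for the standard $\gamma$-factor of $\GL_2$, which arises from $G=\GL_3$. Let $k=\BQ_p$ with $p$ odd, let $\ker\psi=\BZ_p$, and let $l\ge3$. Choose unitary characters $\eta$ and $\chi$ of $k^\times$ such that $\eta(\exp u)=\psi(xu)$ and $\chi(\exp u)=\psi(yu)$ for $u\in p\BZ_p$, where $\val x=-2l$ and $\val y=-l-1$. The standard evaluation of Gauss sums of even conductor gives $\gamma(\frac12,\eta,\psi)=\eta(x)\i\psi(x)$. The same formula holds for $\chi^{\pm1}\eta$ with $x\pm y$ in place of $x$. Hence
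\[\frac{\gamma(\frac12,\chi\eta,\psi)\,\gamma(\frac12,\chi\i\eta,\psi)}{\gamma(\frac12,\eta,\psi)^2}=\psi\Big(-x\log\Big(1-\frac{y^2}{x^2}\Big)-y\log\frac{x+y}{x-y}\Big)=\psi(-y^2/x)\ne1.\]
The principal series induced from $(\chi,\chi\i)$ and from $(1,1)$ have the same central character, and their levels are at most $l+c$. They are distinguished by the twist $\eta$, of depth $2l-1$.
\end{remark}

\end{document}
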